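\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,latexsym}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\proof}{\noindent{\bf Proof. }}
\newcommand{\eproof}{\hfill$\Box$\medskip}

\begin{document}
\title{Tight frames of spherical harmonics and the codimension of minimal spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let a round $d$-dimensional sphere, $d\geq 2$, be immersed isometrically and minimally into the unit sphere of $\RR^N$. The components of the immersion are then spherical harmonics of a common degree $k$. We consider the problem, raised by do Carmo and Wallach in 1971, of how small $N$ can be. For $d=2$, Calabi showed that the least value is $2k+1$. For $d\geq 3$ it appears to have been unknown whether $N$ has to grow with $k$ at all, while the available constructions use on the order of $k^{\lfloor d/2\rfloor}$ components or more. We prove that $N$ has to grow: for fixed $d$ and $N$ only finitely many degrees occur, even for eigenmaps that are not isometric. We also prove that $N\leq C_d\,k\log^2k$ always suffices, so that the exponent does not increase with $d$. The construction treats an immersion as a $1$-tight frame of the bundle of $1$-jets. Like Kuchment's approach to Wannier functions, it obtains such a frame by adding a complement of controlled dimension. The resulting maps embed the sphere for odd $k$ and the projective space for even $k$. They are regular solutions of the defining equations, and among regular solutions the bound is sharp up to the factor $\log^2k$. For arbitrary solutions the exact rate of growth is left open.
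\end{abstract}

\section{Introduction}

Isometric minimal immersions between round spheres are a classical subject of submanifold geometry (see \cite{dCW,DZ,Toth} and references there). By a theorem of Takahashi \cite{Tak}, their components are spherical harmonics of one degree $k$, and this degree determines the curvature of the immersed sphere. A whole orthonormal basis of harmonics of degree $k$, suitably scaled, always gives such an immersion, called the standard one. Calabi \cite{Calabi} proved that there are no others for $S^2$. Do Carmo and Wallach \cite{dCW} found large families of others for $S^d$ when $d\geq3$ and $k\geq4$, and asked how small the dimension of the target can be.

Moore \cite{Moore} showed that the target sphere has dimension at least $2d$ when $k\geq2$. Further lower bounds, obtained from infinitesimal rotations, are due to Toth \cite{Toth}. In the other direction, Ejiri \cite{Ejiri}, Mashimo \cite{Mashimo}, and DeTurck and Ziller \cite{DZ} used the group structure of $S^3$ to produce examples whose codimension is linear in $k$.

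To our knowledge, two basic questions have remained unanswered.
\begin{enumerate}
\item For $d\geq3$, can a fixed sphere contain minimally immersed round $d$-spheres of arbitrarily high degree, that is, of arbitrarily large radius?
\item Is the linear growth seen for $d=2,3$ special to these dimensions, or can one come close to it for every $d$?
\end{enumerate}
We answer both. A few definitions are needed to state the results.

\begin{definition}\label{D:maps}
Let $g$ be the metric of the unit sphere $S^d$, let $\HH_k$ be the space of real spherical harmonics of degree $k\geq 1$, and put $\lambda=k(k+d-1)$. Let $f=(f_1,\dots,f_N)\in\HH_k^N$.
\begin{itemize}
\item $f$ is an {\bf eigenmap} of degree $k$ if $\sum f_j^2=1$ on $S^d$.
\item An eigenmap is a {\bf spherical minimal immersion} if also $\sum df_j^2=(\lambda/d)\,g$.
\item A spherical minimal immersion is {\bf regular} if the differential at $f$ of the map $f\mapsto(\sum f_j^2,\sum df_j^2)$, from $\HH_k^N$ to the linear span of its values, is onto.
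\end{itemize}
\end{definition}

By \cite{Tak}, spherical minimal immersions of degree $k$ are exactly the isometric minimal immersions into $S^{N-1}$ of the $d$-sphere of curvature $d/\lambda$, and no other curvatures occur.

\begin{definition}\label{D:N}
We denote by $N(d,k)$ the least number of components of a spherical minimal immersion of $S^d$ of degree $k$.
\end{definition}

\begin{remark}\label{R:known}
For fixed $d$, the previously available upper bounds are as follows.
\begin{itemize}
\item $N(2,k)=2k+1$ by \cite{Calabi}, and $N(3,k)=O(k)$ by \cite{Mashimo,DZ}.
\item The standard immersion gives $O(k^{d-1})$, and the general rank bound of Barvinok and Pataki \cite{Barv,Pataki} gives $O(k^{d/2})$.
\item Splitting the standard immersion under a maximal torus and applying Carath\'eodory's theorem gives $O(k^{\lfloor d/2\rfloor})$. We know of no better bound for $d\geq4$.
\end{itemize}
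\end{remark}

Our main results are the following two theorems.

\medskip
\noindent{\bf Theorem \ref{T:finite}} {\em For every $d\geq2$ and $N\geq1$ there is a number $k_0(d,N)$ such that every eigenmap $S^d\to S^{N-1}$ has degree at most $k_0(d,N)$. In particular, $N(d,k)\to\infty$ as $k\to\infty$.}

\medskip
\noindent{\bf Theorem \ref{T:main}} {\em For every $d\geq2$ and $k\geq2$ there is a regular spherical minimal immersion $S^d\to S^{N-1}$ of degree $k$ with
$$
N\leq C_d\,k\log^2k .
$$
It can be chosen to be an embedding if $k$ is odd, and to induce an embedding of $\RR P^d$ if $k$ is even. Every regular spherical minimal immersion of degree $k$ has $N\geq c_d\,k$.}
\medskip

These results do not determine the order of $N(d,k)$. The proof of the first theorem gives no rate, and the linear lower bound in the second is proved only for regular immersions.

The construction resembles one in Kuchment's paper \cite{Kuch} (see also \cite{AK}). There one wants a basis of a vector bundle consisting of sections from a restricted class, namely analytic ones. When no basis exists, one adds a complement of controlled dimension and obtains a $1$-tight frame, the projection of an orthonormal basis of a larger trivial bundle. A spherical minimal immersion is also a $1$-tight frame from a restricted class: it consists of $1$-jets of elements of $\HH_k$. We show that any system of harmonics becomes such a frame after it is scaled and a small complement is added.

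The tools have to be different, because $\HH_k$ is not closed under multiplication by functions. Neither Oka's principle nor pointwise orthonormalization is available. We build the complement from random blocks, each of which corrects the error of the preceding ones, as in the ``golfing scheme'' of Gross \cite{Gross}. One further block is held in reserve to absorb the last small error exactly, a device that goes back to Nash \cite{Nash}. Theorem \ref{T:finite}, which shows that unbounded redundancy is necessary, has an independent proof by differential algebra.

The paper is organized as follows. Section \ref{S:notions} collects the known results that we use. Section \ref{S:frames} restates the problem in terms of frames and matrices. Section \ref{S:fixed} treats a fixed target and proves Theorem \ref{T:finite}. Section \ref{S:complement} constructs the complements and proves Theorem \ref{T:main}.

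\section{Main notions and preliminary results}\label{S:notions}

Throughout, $d\geq2$. The letter $C$ denotes absolute constants, and $c_d,C_d$ denote positive constants depending only on $d$. For real matrices, $\|\cdot\|$ is the operator norm, $\langle A,B\rangle=\tr(AB^T)$, and $\|\cdot\|_2$ is the corresponding Hilbert--Schmidt norm. Inequalities between symmetric matrices are inequalities of quadratic forms.

We identify $\HH_k$ with the space of harmonic homogeneous polynomials of degree $k$ on $\RR^{d+1}$ and write $Q=x_1^2+\dots+x_{d+1}^2$. The spaces $\HH_k$ are pairwise inequivalent irreducible representations of $O(d+1)$, and
\begin{equation}\label{E:dim}
c_dk^{d-1}\leq \dim\HH_k\leq C_dk^{d-1}.
\end{equation}
The next fact is well known.

\begin{lemma}\label{L:products}
Products of pairs of elements of $\HH_k$ span all homogeneous polynomials of degree $2k$.
\end{lemma}
\proof
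The span is an invariant subspace of $\bigoplus_{j=0}^kQ^{k-j}\HH_{2j}$. It contains the square of a zonal harmonic. By Dougall's formula \cite[Section 6.8]{AAR}, the square of the Gegenbauer polynomial $C_k^{\nu}$, $\nu=(d-1)/2>0$, is a combination of $C_0^\nu,C_2^\nu,\dots,C_{2k}^\nu$ with strictly positive coefficients. Hence no summand is missing.
\eproof

For Section \ref{S:fixed} we need one theorem of differential algebra. Let $\QQ\{u_1,\dots,u_p\}$ be the polynomial ring over $\QQ$ in the symbols $\partial^\alpha u_\nu$, where $\partial_1,\dots,\partial_q$ are commuting derivations. An ideal is called {\bf differential} if it is stable under all $\partial_i$.

\begin{theorem}[Ritt--Raudenbush; see \cite{Ritt,Kolchin}]\label{T:RR}
Every increasing sequence of radical differential ideals of $\QQ\{u_1,\dots,u_p\}$ is eventually constant.
\end{theorem}

For Section \ref{S:complement} we need two estimates for Gaussian matrices. The first is \cite[Theorem 4.1.1]{Tropp}. The second is the norm bound of Bandeira, Boedihardjo and van Handel \cite[Theorem 1.2]{BBvH}, in the case when the covariance matrix of the entries has norm one.

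\begin{theorem}\label{T:gauss}
Let $X=\sum_i\gamma_iB_i$, where the $\gamma_i$ are independent standard Gaussian variables and the $B_i$ are fixed real $n_1\times n_2$ matrices. Put $\sigma^2=\max(\|\EE XX^T\|,\|\EE X^TX\|)$.
\begin{enumerate}
\item One has $\EE\|X\|\leq\sigma\sqrt{2\log(n_1+n_2)}$.
\item If $n_1=n_2=n$ and the $B_i$ are symmetric and orthonormal for $\langle\cdot,\cdot\rangle$, then $\EE\|X\|\leq C(\sigma+\log^{3/2}n)$.
\end{enumerate}
\end{theorem}

We also use the following {\bf comparison principle}: enlarging the covariance of a centered Gaussian vector does not decrease the expectation of any seminorm of it. Indeed, enlarging the covariance amounts to adding an independent centered vector, and Jensen's inequality applies.

\section{Minimal immersions as tight frames}\label{S:frames}

Vectors $\psi_j$ of a Euclidean space form a {\bf $1$-tight frame} if $\sum_j(\psi,\psi_j)^2=|\psi|^2$ for every $\psi$. Give the bundle of $1$-jets $\RR\oplus T^*S^d$ the norm $|(a,\xi)|^2=a^2+(d/\lambda)|\xi|^2$. The jets $(f_j,df_j)$ form a $1$-tight frame in every fiber exactly when
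$$
\sum f_j^2=1,\qquad \sum f_j\,df_j=0,\qquad \sum df_j^2=(\lambda/d)\,g .
$$
The middle identity follows from the first. Thus spherical minimal immersions are the same as $1$-tight frames made of jets of elements of $\HH_k$. The jet bundle is trivial, so the redundancy of these frames, unlike that in \cite{Kuch}, has no topological cause.

Let $n=\dim\HH_k$. Choose a basis $Y_1,\dots,Y_n$ of $\HH_k$ which is orthogonal in $L^2$ of the invariant probability measure, with $\int Y_i^2=1/n$. Regard $Y=(Y_1,\dots,Y_n)$ as a column. Then $Y(hx)=\pi(h)Y(x)$ for $h\in O(d+1)$, where $\pi$ is an irreducible orthogonal representation. By invariance, $|Y|^2=1$ and $\sum dY_i^2$ is a multiple of $g$. Applying the Laplacian of $S^d$ to $|Y|^2=1$ shows that the multiple is $\lambda/d$. So $Y$ is a spherical minimal immersion, the standard one.

Every element of $\HH_k^N$ equals $F^TY$ for a unique $n\times N$ matrix $F$. Define a space of symmetric $n\times n$ matrices by
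\begin{equation}\label{E:K}
\K=\operatorname{span}\{\,Y(x)Y(x)^T,\ dY(v)\,dY(v)^T:\ x\in S^d,\ v\in TS^d\,\}.
\end{equation}
Let $A_1,\dots,A_m$ be an orthonormal basis of $\K$, and let
$$
\Pi(B)=\sum_a\langle B,A_a\rangle A_a
$$
be the orthogonal projection of the space of all $n\times n$ matrices onto $\K$. Note that $\Pi(B^T)=\Pi(B)$.

\begin{lemma}\label{L:matrix}
The map $F^TY$ is a spherical minimal immersion if and only if
\begin{equation}\label{E:main}
\Pi(FF^T)=\Pi(I).
\end{equation}
It is regular if and only if, in addition, $AF\neq0$ for every nonzero $A\in\K$.
\end{lemma}
\proof
For a symmetric matrix $X$ put $\mathcal L(X)=(Y^TXY,\ dY^TX\,dY)$. The kernel of $\mathcal L$ is the orthogonal complement of $\K$, so $\mathcal L$ maps $\K$ isomorphically onto the range of $\mathcal L$. If $f=F^TY$, then $(\sum f_j^2,\sum df_j^2)=\mathcal L(FF^T)$, and these values span the range. Since $\mathcal L(I)=(1,(\lambda/d)g)$, the first claim follows.

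Regularity now means that the differential $Z\mapsto2\Pi(ZF^T)$ maps onto $\K$. Its adjoint is $A\mapsto2AF$, which gives the second claim.
\eproof

\begin{lemma}\label{L:beta}
One has
$$
\sum_aA_a^2=\frac mn\,I,\qquad c_dk\leq\frac mn\leq C_dk .
$$
\end{lemma}
\proof
The matrix $\sum A_a^2$ does not depend on the orthonormal basis of $\K$. Since $\K$ is invariant under conjugation by $\pi(h)$, this symmetric matrix commutes with $\pi$. By irreducibility it is scalar, and its trace is $m$.

The number $m$ is the rank of $\mathcal L$. The pair $\mathcal L(X)$ is determined by the homogeneous polynomial $Y^TXY$ of degree $2k$ and the $(d+1)^2$ homogeneous polynomials $\partial_iY^TX\,\partial_jY$ of degree $2k-2$. Hence $m\leq C_dk^d$. By Lemma \ref{L:products}, $m\geq\binom{2k+d}{d}$. It remains to use (\ref{E:dim}).
\eproof

\begin{corollary}\label{C:regular}
A regular spherical minimal immersion of degree $k$ has $N\geq m/n\geq c_dk$ components.
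\end{corollary}
\proof
The map $A\mapsto AF$ is an injection of $\K$ into a space of dimension $nN$.
\eproof

This count says nothing about solutions that are not regular. They are the subject of the next section.

\section{A fixed target sphere}\label{S:fixed}

\begin{theorem}\label{T:finite}
For every $d\geq2$ and $N\geq1$ there is a number $k_0(d,N)$ such that every eigenmap $S^d\to S^{N-1}$ has degree at most $k_0(d,N)$. In particular, $N(d,k)\to\infty$ as $k\to\infty$.
\end{theorem}

The proof expands a harmonic polynomial away from the complex cone $Q=0$. This expansion is familiar from conformal geometry \cite{GJMS}. It turns the degree into a parameter of one fixed sequence of differential equations. An eigenmap of degree $k$ satisfies the first $k$ of these equations and violates the next one.

\medskip
\proof
Let $f=(f_1,\dots,f_N)$ be an eigenmap of degree $k$. By homogeneity,
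\begin{equation}\label{E:sos}
f\cdot f=Q^k\quad\mbox{on }\CC^{d+1},
\end{equation}
where the dot denotes the complex bilinear product. Use the coordinates $p=x_1+ix_2$, $q=x_1-ix_2$ and $y=(x_3,\dots,x_{d+1})$. In them
$$
Q=pq+y\cdot y,\qquad \Delta=4\partial_p\partial_q+\Delta_y .
$$
Define polynomial maps $\varphi_j:\CC^{d-1}\to\CC^N$ by
$$
f(1,\,s-y\cdot y,\,y)=\sum_{j=0}^ks^j\varphi_j(y).
$$
Since $Q=s$ at this point, (\ref{E:sos}) gives
\begin{equation}\label{E:coeff}
\sum_{i+j=l}\varphi_i\cdot\varphi_j=\delta_{lk},\qquad 0\leq l\leq k .
\end{equation}

Next we express all $\varphi_j$ through $\varphi_0$. By homogeneity, for $p\neq0$,
\begin{equation}\label{E:expand}
f=\sum_{j=0}^kQ^j\,p^{k-2j}\varphi_j(y/p).
\end{equation}
If $h$ is homogeneous of degree $w$ in $d+1$ variables, then
$$
\Delta(Q^jh)=Q^j\Delta h+2j(2w+2j+d-1)\,Q^{j-1}h .
$$
For $h=p^w\varphi(y/p)$, which does not depend on $q$, we have $\Delta h=p^{w-2}(\Delta_y\varphi)(y/p)$. Apply $\Delta$ to (\ref{E:expand}), set $p=1$, and take the coefficient of $s^{j-1}$. As $\Delta f=0$, this yields
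$$
2j(2k+d-1-2j)\,\varphi_j=-\Delta_y\varphi_{j-1},\qquad 1\leq j\leq k .
$$
Introduce the polynomials
$$
D_0(\kappa)=1,\qquad D_j(\kappa)=\prod_{i=1}^j2i\,(2\kappa+d-1-2i).
$$
Because $d\geq2$, we have $D_j(k)\neq0$ for all $j\leq k$. Therefore
\begin{equation}\label{E:phi}
\varphi_j=\frac{(-1)^j}{D_j(k)}\,\Delta_y^j\varphi_0,\qquad 0\leq j\leq k .
\end{equation}

Now consider the ring $\mathcal R=\QQ\{\kappa,u_1,\dots,u_N\}$ with $d-1$ derivations, and write $\Lambda=\partial_1^2+\dots+\partial_{d-1}^2$. For every $l\geq0$ put
$$
P_l=\sum_{i+j=l}\frac{D_l(\kappa)}{D_i(\kappa)}\,\frac{D_l(\kappa)}{D_j(\kappa)}\,\sum_{\nu=1}^N(\Lambda^iu_\nu)(\Lambda^ju_\nu).
$$
The two quotients are polynomials, so $P_l\in\mathcal R$. The sequence $(P_l)$ depends only on $d$ and $N$. Let $\mathcal I_l$ be the smallest radical differential ideal containing $P_0,\dots,P_l$. By Theorem \ref{T:RR}, there is $k_0=k_0(d,N)$ such that every $P_l$ belongs to $\mathcal I_{k_0}$.

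Let $\chi:\mathcal R\to\CC[y]$ be the homomorphism of differential rings that sends $\kappa$ to the constant $k$ and $(u_1,\dots,u_N)$ to $\varphi_0$. Its kernel is a prime, hence radical, differential ideal. By (\ref{E:coeff}) and (\ref{E:phi}),
$$
\chi(P_l)=0\quad(l<k),\qquad \chi(P_k)=(-1)^kD_k(k)^2\neq0 .
$$
If $k>k_0$, the first relations give $\mathcal I_{k_0}\subset\ker\chi$. Then $\chi(P_k)=0$, a contradiction.
\eproof

\begin{remark}
For $d=1$ one has $D_k(k)=0$, and the argument fails. It must fail, since $z\mapsto z^k$ is an eigenmap of the circle for every $k$.
\end{remark}

\begin{corollary}\label{C:finite}
Let $d\geq2$ and $N$ be fixed.
\begin{enumerate}
\item Round $d$-spheres of only finitely many radii admit isometric minimal immersions into the unit sphere $S^{N-1}$.
\item Only finitely many homotopy classes of maps $S^d\to S^{N-1}$ contain an eigenmap. In particular, eigenmaps $S^d\to S^d$ realize only finitely many Brouwer degrees.
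\end{enumerate}
\end{corollary}
\proof
The radius is determined by the degree $k$. The eigenmaps of a given degree form a real algebraic set, which has finitely many path components.
\eproof

\section{Complements of small dimension}\label{S:complement}

We now solve (\ref{E:main}) by a matrix with few columns. The only geometric input is Lemma \ref{L:beta}, so we work in a general setting.

Until Theorem \ref{T:main}, let $\K$ be any nonzero space of real symmetric $n\times n$ matrices, $n\geq2$, with orthonormal basis $A_1,\dots,A_m$ and orthogonal projection $\Pi$. Note that $m\leq n^2$. Put
$$
\beta=\Big\|\sum_aA_a^2\Big\|,\qquad L=\log(2n),\qquad b=\beta+L^3 .
$$

We begin with an approximate result. Gaussian sampling is the usual way to lower rank approximately (see, e.g., \cite{BarvBook}). What matters here is that the error is measured in the operator norm.

\begin{proposition}\label{P:approx}
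Let $0\leq\Sigma\leq tI$. There is a matrix $F$ with at most $CbL$ columns such that
$$
\|\Pi(FF^T-\Sigma)\|\leq t/4 .
$$
\end{proposition}
\proof
We may assume $t=1$. Let $r=\lceil C_1bL\rceil$, where the absolute constant $C_1\geq1$ is chosen below. In particular, $r\geq\beta$. If $r\geq n$, take $F=\Sigma^{1/2}$. So assume $r<n$.

Let $G,G'$ be independent $n\times r$ matrices with independent standard Gaussian entries. Put $U=\Sigma^{1/2}G$ and $U'=\Sigma^{1/2}G'$. The pair
$$
V=(U+U')/\sqrt2,\qquad V'=(U-U')/\sqrt2
$$
has the same law as $(U,U')$, and $UU^T-U'U'^T=VV'^T+V'V^T$. Since $\EE\,U'U'^T=r\Sigma$, Jensen's inequality and two uses of the comparison principle give
\begin{equation}\label{E:decouple}
\EE\|\Pi(UU^T-r\Sigma)\|\leq2\,\EE\|\Pi(VV'^T)\|\leq2\,\EE\|\Pi(GG'^T)\| .
\end{equation}

Let $T_G$ be the operator $A\mapsto AG$ from $\K$ to the space of $n\times r$ matrices, both with the Hilbert--Schmidt norm. We have
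$$
\Pi(GG'^T)=\sum_a\langle A_aG,G'\rangle A_a .
$$
For fixed $G$, the coefficients form a centered Gaussian vector with covariance $T_G^*T_G\leq\|T_G\|^2\,\mathrm{Id}$. By the comparison principle and the second part of Theorem \ref{T:gauss},
\begin{equation}\label{E:cond}
\EE_{G'}\|\Pi(GG'^T)\|\leq\|T_G\|\ \EE\Big\|\sum_a\gamma_aA_a\Big\|\leq C\sqrt b\,\|T_G\| .
\end{equation}

The operator $T_G$ is itself a centered Gaussian matrix, of size $nr\times m$. It satisfies $\EE\,T_G^*T_G=r\,\mathrm{Id}$ and, for every $n\times r$ matrix $Z$,
$$
\EE\,T_GT_G^*Z=\sum_a\EE\,\langle G,A_aZ\rangle A_aG=\sum_aA_a^2Z .
$$
So its parameter $\sigma^2$ equals $\max(r,\beta)=r$. As $nr+m\leq2n^2$, the first part of Theorem \ref{T:gauss} gives $\EE\|T_G\|\leq2\sqrt{rL}$.

Combining this with (\ref{E:decouple}) and (\ref{E:cond}), we find for $F=U/\sqrt r$ that
$$
\EE\|\Pi(FF^T-\Sigma)\|\leq C\sqrt{bL/r}.
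$$
This is at most $1/4$ when $C_1$ is large enough, and then some realization of $F$ has the required property.
\eproof

An approximate solution does not give a minimal immersion, and dividing a map by its length takes its components out of $\HH_k$. The next theorem shows that the error can be removed exactly, at the cost of one more logarithm in the number of columns. It is the counterpart of the lemma on complementary bundles in \cite{Kuch}.

\begin{theorem}\label{T:complement}
Let $E$ be any real matrix with $n$ rows. There are $\varepsilon>0$ and a matrix $F$ with at most $CbL^2$ columns such that
$$
\Pi(\varepsilon^2EE^T+FF^T)=\Pi(I)
$$
and $AF\neq0$ for every nonzero $A\in\K$.
\end{theorem}
\proof
We first prove two auxiliary statements. They provide the block held in reserve and describe the errors it can absorb.

\begin{lemma}\label{L:free}
There is a matrix $W$ with at most $CbL$ columns such that $\|W\|_2^2\leq8n$ and $\|AW\|_2\geq\|A\|_2$ for all $A\in\K$.
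\end{lemma}

Let $\xi$ be a standard Gaussian vector in $\RR^n$. Define a positive semidefinite operator $M$ on $\K$ by $\langle MA,A'\rangle=A\xi\cdot A'\xi$. Then $\EE M=\mathrm{Id}$. Every real matrix $B$ satisfies $\EE(\xi^TB\xi)^2\leq(\tr B)^2+2\|B\|_2^2$. Hence, for $A\in\K$,
\begin{align*}
\EE\|MA\|_2^2=\sum_a\EE(\xi^TAA_a\xi)^2
&\leq\sum_a\langle A,A_a\rangle^2+2\sum_a\|AA_a\|_2^2\\
&\leq(1+2\beta)\|A\|_2^2 .
\end{align*}
That is, $\EE M^2\leq\theta^{-1}\mathrm{Id}$ with $\theta=(1+2\beta)^{-1}$. Since $e^{-x}\leq1-x+x^2/2$ for $x\geq0$, we get $\EE e^{-\theta M}\leq(1-\theta/2)\,\mathrm{Id}$.

Let $G$ have $r$ independent columns distributed as $\xi$, and let $S$ be the sum of the corresponding copies of $M$. Then $\langle SA,A\rangle=\|AG\|_2^2$. Apply the Golden--Thompson inequality $\tr e^{B+B'}\leq\tr(e^Be^{B'})$ to one summand at a time, as in \cite{AW}. This gives $\EE\tr e^{-\theta S}\leq me^{-\theta r/2}$. By Markov's inequality, the least eigenvalue of $S$ is at most $r/4$ with probability at most $me^{-\theta r/4}$.

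For $r=\lceil4\theta^{-1}\log(4m)\rceil\leq CbL$ this probability is at most $1/4$. Also, $\|G\|_2^2>2nr$ has probability at most $1/2$. Choose $G$ outside both events and put $W=2G/\sqrt r$. This proves Lemma \ref{L:free}.

\begin{lemma}\label{L:absorb}
Suppose that $s>0$ and $\|AF_0\|_2\geq s\|A\|_2$ for all $A\in\K$. If $R\in\K$ and $\|R\|_2\leq s^2/2$, there is a matrix $F_0'$ of the same size as $F_0$ such that
$$
\Pi(F_0'F_0'^T)=\Pi(F_0F_0^T)+R
$$
and $AF_0'\neq0$ for every nonzero $A\in\K$.
\end{lemma}

The map $Z\mapsto2\Pi(ZF_0^T)$ has the adjoint $A\mapsto2AF_0$. It therefore has a linear right inverse $\Psi$, defined on $\K$, of norm at most $1/(2s)$. Consider the map
$$
Z\mapsto\Psi\big(R-\Pi(ZZ^T)\big)
$$
on the ball $\|Z\|_2\leq s/2$. Its values have norm at most $(s^2/2+s^2/4)/(2s)<s/2$. On this ball $\|ZZ^T-Z'Z'^T\|_2\leq s\|Z-Z'\|_2$, so the map is a contraction with constant $1/2$. If $Z$ is its fixed point, then $F_0'=F_0+Z$ satisfies the required identity, and $\|AF_0'\|_2\geq(s/2)\|A\|_2$. This proves Lemma \ref{L:absorb}.

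\medskip
We turn to the theorem. Put $s=(32n)^{-1/2}$ and $F_0=sW$, so that $\|F_0\|_2^2\leq1/4$. Choose $\varepsilon>0$ with $\varepsilon^2\|E\|_2^2\leq1/4$. We construct matrices $F_1,F_2,\dots$, each with at most $CbL$ columns, and matrices $R_0,R_1,\ldots\in\K$ such that
\begin{equation}\label{E:induct}
\Pi\Big(\varepsilon^2EE^T+\sum_{i=0}^jF_iF_i^T+2^{-j}I+R_j\Big)=\Pi(I),\qquad\|R_j\|\leq2^{-j-1}.
\end{equation}

For $j=0$ take $R_0=-\Pi(\varepsilon^2EE^T+F_0F_0^T)$. Then $\|R_0\|\leq\|R_0\|_2\leq1/2$.

Suppose that (\ref{E:induct}) holds for some $j$. The matrix $\Sigma=2^{-j-1}I+R_j$ satisfies $0\leq\Sigma\leq2^{-j}I$. Let $F_{j+1}$ be given by Proposition \ref{P:approx} for this $\Sigma$, and put
$$
R_{j+1}=\Pi(\Sigma-F_{j+1}F_{j+1}^T).
$$
Then $\|R_{j+1}\|\leq2^{-j-2}$, and
$$
\Pi(2^{-j}I+R_j)=\Pi(2^{-j-1}I+\Sigma)=\Pi(F_{j+1}F_{j+1}^T+2^{-j-1}I+R_{j+1}).
$$
This is (\ref{E:induct}) for $j+1$.

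Stop at the least $J$ with $2^J\geq128\,n^{3/2}$, so that $J\leq CL$. The remaining term $R=\Pi(2^{-J}I+R_J)$ satisfies
$$
\|R\|_2\leq2^{1-J}\sqrt n\leq\frac1{64n}=\frac{s^2}2 .
$$
By Lemma \ref{L:absorb}, it can be absorbed by changing $F_0$ to $F_0'$. The block matrix $F=[F_0',F_1,\dots,F_J]$ then satisfies the required identity. It has at most $CbL^2$ columns, and $AF\neq0$ because $AF_0'\neq0$.
\eproof

We can now return to the sphere.

\begin{theorem}\label{T:main}
For every $d\geq2$ and $k\geq2$ there is a regular spherical minimal immersion $S^d\to S^{N-1}$ of degree $k$ with
$$
N\leq C_d\,k\log^2k .
$$
It can be chosen to be an embedding if $k$ is odd, and to induce an embedding of $\RR P^d$ if $k$ is even. Every regular spherical minimal immersion of degree $k$ has $N\geq c_d\,k$.
\end{theorem}
\proof
We first check that the standard immersion $Y$ separates points $x,x'\in S^d$ with $x'\neq\pm x$. Since $d\geq2$, there is a unit vector $v$ orthogonal to both. The complex harmonic polynomial $z\mapsto(x\cdot z+i\,v\cdot z)^k$ has modulus $1$ at $x$ and modulus less than $1$ at $x'$. So $Y(x)\neq Y(x')$.

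As $Y(-x)=(-1)^kY(x)$, the map $Y$ embeds $S^d$ for odd $k$ and $\RR P^d$ for even $k$. By Whitney's projection argument, there is an $n\times(2d+1)$ matrix $E$ such that $E^TY$ embeds the same manifold.

Apply Theorem \ref{T:complement} to this $E$ and to the space $\K$ defined in (\ref{E:K}). By Lemma \ref{L:beta} and (\ref{E:dim}),
$$
\beta\leq C_dk,\qquad L\leq C_d\log k,\qquad b\leq C_dk .
$$
The matrix $[\varepsilon E,F]$ thus has at most $C_dk\log^2k$ columns. By Lemma \ref{L:matrix}, the map $(\varepsilon E^TY,\,F^TY)$ is a regular spherical minimal immersion. It embeds $S^d$, respectively $\RR P^d$, because its first $2d+1$ components already do. The last claim is Corollary \ref{C:regular}.
\eproof

\section{Conclusion}
\begin{enumerate}
\item For every $d\geq2$, the least number of components of a spherical minimal immersion of degree $k$ tends to infinity with $k$ and is $O(k\log^2k)$. The same holds for eigenmaps. Compared with the results recalled in the introduction, the first statement is new for $d\geq3$ and the second for $d\geq4$.

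\item In terms of radii, the round $d$-spheres that can be minimally immersed in $S^{N-1}$ have bounded radius. For large $N$, some of them are embedded and have radius at least $c_dN/\log^2N$.

\item Among regular immersions the least number of components is $k^{1+o(1)}$. We expect $N(d,k)$ itself to be of order $k$, but have not proved this. Our lower bound for arbitrary immersions rests on Theorem \ref{T:RR} and gives no explicit rate.

\item Theorem \ref{T:complement} applies to any space $\K$ of quadratic forms that is invariant under an irreducible orthogonal representation on $\RR^n$, since then $\beta=m/n$ as in Lemma \ref{L:beta}. In that setting the equation $\Pi(X)=\Pi(I)$ has a positive semidefinite solution of rank $O\big((m/n+\log^3n)\log^2n\big)$. The general bound of \cite{Barv,Pataki} is $O(\sqrt m)$.
\end{enumerate}

\end{document}
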